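\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{ques}[theo]{Question}
\def\qed{\hfill \rule{4pt}{7pt}\medskip}
\def\pf{\noindent {\it Proof. }}
\def\HH{{\cal H}}

\begin{document}

\title{Subdivisions of $K_5$ in 4-connected graphs\\ of large tree-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
He, Wang and Yu proved the Kelmans-Seymour conjecture that every 5-connected nonplanar graph contains a subdivision of $K_5$. We show that connectivity 4 is enough once the tree-width exceeds an absolute constant. Here 4 cannot be replaced by 3, nor tree-width by order or path-width. More generally, for $k=4$ and $k=5$ we determine all graphs that occur as a subdivision in every $k$-connected nonplanar graph of sufficiently large tree-width. It follows that a minimum counterexample to Haj\'os' conjecture on 4-coloring has bounded tree-width.

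\bigskip
AMS Subject Classification: 05C10, 05C40, 05C83

Keywords: $K_5$-subdivision, connectivity, tree-width, independent paths, grid minor.
\end{abstract}

\section{Introduction}

We write $TH$ for a subdivision of a graph $H$, and call the vertices of $TH$ that represent vertices of $H$ its {\it branch} vertices.

By Kuratowski's theorem, every nonplanar graph contains $TK_5$ or $TK_{3,3}$, and one would like to know when the first must occur. Mader \cite{Ma98} proved Dirac's conjecture that $3n-5$ edges on $n\ge 3$ vertices force $TK_5$. Kelmans and Seymour conjectured that every 5-connected nonplanar graph contains $TK_5$. Ma and Yu \cite{MY13} proved this for graphs containing $K_4^-$, and He, Wang and Yu \cite{HWY} proved it in general.

That theorem says nothing about graphs with a 4-cut, and $K_{4,4}$ shows that such graphs need not contain $TK_5$. They are the graphs that matter for Haj\'os' conjecture that graphs with no $TK_5$ are 4-colorable, because a minimum counterexample is 4-connected \cite{YZ06}. Its 4-cuts were studied further in \cite{SY16,XXYY}. We prove that all 4-connected exceptions have bounded tree-width.

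\begin{theo}\label{main}
There is an integer $w$ such that every $4$-connected nonplanar graph of tree-width at least $w$ contains $TK_5$.
\end{theo}

The connectivity is best possible: there are 3-connected nonplanar cubic graphs of arbitrarily large tree-width, and no cubic graph contains $TK_5$. In Section 6 we show that large order, or even large path-width, would not be enough. Combining Theorem~\ref{main} with \cite{HWY} gives the following strengthening of the Kelmans-Seymour theorem.

\begin{coro}\label{structure}
If $G$ contains no $TK_5$, then $G$ is planar, or $G$ has a cut of size at most $3$, or $G$ has a $4$-cut and tree-width less than $w$.
\end{coro}

This corollary is the only place where the theorem of \cite{HWY} is used. We do not reprove that theorem for graphs of small tree-width.

Theorem~\ref{main} is a case of a result for every connectivity $k\ge4$. Let $H^{+j}$ be obtained from $H$ by adding $j$ pairwise nonadjacent vertices, each adjacent to all vertices of $H$. Let $\HH(d,0)$ be the class of graphs with maximum degree at most $d$ and crossing number at most 1. For $j\ge 1$, let $\HH(d,j)$ be the class of planar graphs with maximum degree at most $d$.

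\begin{theo}\label{general}
Let $k\ge 4$, and let $H_j\in \HH(k-j,j)$ for $0\le j\le k-3$. There is an integer $w$ such that every $k$-connected nonplanar graph of tree-width at least $w$ contains $TH_j^{+j}$ for some $j$.
\end{theo}

For $k=4$ and $k=5$ this leads to an exact answer.

\begin{theo}\label{exact}
Let $k\in\{4,5\}$ and let $H$ be a graph. Every $k$-connected nonplanar graph of sufficiently large tree-width contains $TH$ if, and only if,
\begin{itemize}
\item[$(i)$] $H$ has maximum degree at most $k$ and crossing number at most $1$, and
\item[$(ii)$] for $1\le j\le k-3$, there is a set $Z_j$ of at most $j$ vertices such that $H-Z_j$ is planar and has maximum degree at most $k-j$.
\end{itemize}
\end{theo}

For example, 5-connected nonplanar graphs of large tree-width contain a subdivision of $K_6$ minus two disjoint edges, which itself contains $TK_5$. They need not contain a subdivision of $K_6$ minus one edge.

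The closest earlier result is a theorem of Robertson and Seymour \cite{RS93} on minors (Lemma~\ref{onecrossing}), which is our starting point. Ding, Oporowski, Thomas and Vertigan \cite{DOTV} found the unavoidable minors of large 4-connected nonplanar graphs. Grohe and Marx \cite{GM}, Dvo\v{r}\'ak \cite{Dv}, and Liu and Thomas \cite{LT} proved structure theorems for graphs with no $TH$, for arbitrary $H$. Those theorems allow apex vertices and vortices, so their conclusions fall short of planarity. As in their proofs, we obtain a subdivision by linking many disjoint spiders.

Here is an outline. We begin with a long grid minor with one crossing, and place many spiders with three legs along its middle row. Connectivity gives each spider a fourth leg, and Perfect's lemma lets us keep the ends of the first three. This use of Perfect's lemma comes from \cite[Section 6]{HWY}. We add a counting argument which makes the new leg end in a branch set of its own. If many new legs stay close to their spiders, we link five spiders through the grid and the crossing. Otherwise the new legs can be joined to a single vertex, which becomes the fifth branch vertex, or they can be joined in pairs, which supplies as many crossings as we need. Repeating this step gives Theorem~\ref{general}.

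Section 2 collects known results, and Section 3 deals with paths in grids. The step that adds a leg is in Section 4. We prove Theorems~\ref{main} and \ref{general} in Section 5, and Theorem~\ref{exact} in Section 6. Haj\'os' conjecture is discussed in Section 7.

\medskip

Graphs are finite and simple unless called multigraphs. For integers $a\le b$, let $[a,b]=\{a,\ldots,b\}$ and $[b]=[1,b]$. For a vertex $u$ and a set $A$ of vertices with $u\notin A$, an {\it $n$-fan} from $u$ to $A$ is a set of $n$ paths from $u$ to $A$ that meet only in $u$ and have no internal vertex in $A$. A {\it model} of a graph $J$ in $G$ is a family of disjoint {\it branch sets} $G_c\subseteq V(G)$, $c\in V(J)$, each inducing a connected subgraph, such that $G$ has an edge between $G_c$ and $G_{c'}$ whenever $cc'\in E(J)$. For $X\subseteq V(J)$ we write $G_X=\bigcup_{c\in X}G_c$. If $J[X]$ is connected then so is $G[G_X]$.

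\section{Previous results}

The first lemma is due to Robertson and Seymour \cite{RS93}.

\begin{lem}\label{onecrossing}
For every graph $H$ of crossing number at most $1$ there is an integer $c$ such that every graph with no $H$ minor can be constructed, by clique-sums of order at most $3$, from planar graphs and graphs of tree-width at most $c$.
\end{lem}

If a clique-sum of order at most 3 is 4-connected, then it is a spanning subgraph of one of its two summands, and that summand is again 4-connected. So a 4-connected graph with no $H$ minor is planar or has tree-width at most $c$. Since a minor of maximum degree at most 3 is also a topological minor, we obtain the following.

\begin{lem}\label{base}
For every $H\in\HH(3,0)$ there is an integer $w$ such that every $4$-connected nonplanar graph of tree-width at least $w$ contains $TH$.
\end{lem}

The next lemma is due to Perfect \cite{Pe68}.

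\begin{lem}\label{Perfect}
Suppose a graph has an $n$-fan from $u$ to $A$, and an $\ell$-fan from $u$ to $A$ with ends $a_1,\ldots,a_\ell$, where $\ell\le n$. Then it has an $n$-fan from $u$ to $A$ whose ends include $a_1,\ldots,a_\ell$.
\end{lem}

We also need a finite form of the star-comb lemma (see \cite{Di}). The paths in it may be trivial.

\begin{lem}\label{comb}
Let $n\ge 3$ and $s=n^{2n}$. Let $u_1,\ldots,u_s$ be vertices, not necessarily distinct, of a connected graph. Then one of the following holds:
\begin{itemize}
\item[$(i)$] There are a vertex $z$ and, for $n$ indices $i$, paths from $z$ to $u_i$ that meet only in $z$.
\item[$(ii)$] There are $n$ disjoint paths, each joining some $u_i$ to some $u_{i'}$, where the $2n$ indices are distinct.
\end{itemize}
\end{lem}

\pf Attach a new leaf to $u_i$ for each $i$, and take a minimal tree containing these $s$ leaves. A vertex of degree at least $n$ in the tree gives $(i)$. If there is none, then some path of the tree has $2n$ internal vertices of degree at least 3, as otherwise there are at most $1+(n-2)^{2n-1}<s$ leaves. From each of these $2n$ vertices, leave the path and continue to a leaf. Pairing consecutive ones and deleting the new leaves gives $(ii)$. \qed

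\section{Paths in grids}

We view $\mathbb Z^2$ as the square grid and call its vertices {\it cells}. The cell $(x,y)$ lies in {\it column} $x$ and {\it row} $y$. For $h\ge1$, an {\it $h$-site} is a rectangle $[a,b]\times[-h,h]$ together with a set of cells in its top row, called its {\it ports}. A finite family of $h$-sites is {\it $m$-spaced} if there are at least $m$ columns between any two of them.

Let $[a,b]$ be the smallest interval containing the columns of all sites in such a family. The {\it surroundings} of the family consist of
\begin{itemize}
\item the cells $(x,y)$ with $x\in[a-m,b+m]$ and $h<|y|\le h+m$, and
\item the cells with $|y|\le h$ that lie in no site but are within $m$ columns of one.
\end{itemize}
The following lemma is an elementary instance of the kind of linkage result proved in \cite{RS88}.

\begin{lem}\label{routing}
For every plane graph $F$, the following holds for all sufficiently large $m$ and all $h\ge 1$. Let $S_v$, $v\in V(F)$, be $m$-spaced $h$-sites, where $S_v$ has $d_F(v)$ ports. Then there are disjoint paths $P_e$, $e\in E(F)$, such that
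\begin{itemize}
\item[$(i)$] $P_{uv}$ joins a port of $S_u$ to a port of $S_v$, and its internal cells lie in the surroundings, and
\item[$(ii)$] the paths at $S_v$, read from left to right, follow the cyclic order of the edges at $v$.
\end{itemize}
\end{lem}

\pf The sites can occur in only finitely many left-to-right orders, so it suffices to consider one order. By a homeomorphism of the plane, place the vertices of $F$ on the $x$-axis in that order. Redraw $F$ near each vertex $v$ so that $v$ becomes a short segment $\sigma_v$ of the axis, and the edges at $v$ leave $\sigma_v$ vertically upwards from distinct points, in their original cyclic order.

Approximate the edges by disjoint arcs made of horizontal and vertical pieces. After a small perturbation, no horizontal piece lies on the axis. After shrinking each $\sigma_v$ and rerouting the arcs close to it, the only vertical pieces with $x$-coordinate in $\sigma_v$ are the initial pieces at $\sigma_v$. Let $m$ be at least the total number of pieces.

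Whether two such pieces meet depends only on the order of their coordinates. Keeping that order, move the initial pieces at $\sigma_v$ to the columns of the ports of $S_v$, and let them start in row $h$. Move the other vertical pieces to columns outside the sites but within $m$ columns of them. Move the horizontal pieces above the axis to rows in $[h+1,h+m]$, and those below it to rows in $[-h-m,-h-1]$. The arcs become the desired paths. \qed

\section{Adding a leg}

The next lemma uses one more unit of connectivity either to raise the degrees by one or to produce a new apex vertex.

\begin{lem}\label{step}
Let $d\ge3$, $j\ge 0$, $H\in\HH(d+1,j)$ and $R\in\HH(d,j+1)$. There exists $W\in\HH(d,j)$ such that every $(d+j+1)$-connected graph containing $TW^{+j}$ contains $TH^{+j}$ or $TR^{+(j+1)}$.
\end{lem}

\pf We first define three plane graphs.
\begin{itemize}
\item If $H$ is planar, let $F_1=H$. Otherwise $j=0$. Draw $H$ with one crossing, between two disjoint edges, and obtain $F_1$ by placing a new vertex $q$ at the crossing.
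\item Let $F_2=R$.
\item Let $H^*$ be obtained from $H$ by subdividing every edge once. For each vertex $a$ of $H^*$ add a new vertex $a'$ and, unless $a$ is isolated, move one edge at $a$ from $a$ to $a'$. Call the result $F_3$. Every subdividing vertex has become two leaves, so $F_3$ is a forest. Moreover $d_{F_3}(a)\le d$ and $d_{F_3}(a')\le1$.
\end{itemize}
Choose $m\ge1$ so that Lemma~\ref{routing} holds for $F_1$, $F_2$ and $F_3$. Let
$$n=\max\{3,|V(H^*)|,|V(R)|\},\quad s=n^{2n},\quad N=2s(2n+2),\quad L=2m+2d.$$

Next we define a graph $J$. Start with the grid $[0,(N+1)L-1]\times[-2m-1,2m+1]$. For $i\in[0,N]$, the {\it block} $B_i$ consists of its cells in the columns $[iL,(i+1)L-1]$. Let $x_i=iL+m$. Thus $B_i$ has $2d$ central columns $[x_i,x_i+2d-1]$ and a margin of $m$ columns on each side.

For each $i\in[N]$, delete the $2d$ central cells of $B_i$ in row 0. Add a vertex $c_i$, the {\it core} of $B_i$, adjacent to the cells
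$$e_{i,r}=(x_i+2r-2,\,1)\quad\mbox{and}\quad e'_{i,r}=(x_i+2r-1,\,1),\qquad r\in[d].$$
We regard $c_i$ as lying in $B_i$ and in row 0, and call $e_{i,1},\ldots,e_{i,d}$ the {\it exits} of $c_i$. If $j=0$, we also add both diagonals of the square $[x_0+1,x_0+2]\times[-1,0]$. This defines $J$.

To obtain $W$ from $J$, replace each $c_i$ by a star with $d$ leaves, the $r$th leaf being adjacent to $e_{i,r}$ and $e'_{i,r}$. Then split every cell of degree more than 3 into a path of vertices of degree at most 3, respecting the drawing. So $W\in\HH(d,j)$, and $J$ is a contraction of $W$.

Let $G$ be a $(d+j+1)$-connected graph containing $TW^{+j}$. Let $Z$ be the set of branch vertices representing the $j$ added vertices, and let $v_i$ be the branch vertex representing the center of the $i$th star.

\begin{itemize}
\item[(1)] $J$ has a model whose branch sets partition $V(G)\setminus Z$, with $v_i\in G_{c_i}$, such that the following holds for each $i\in[N]$. There are disjoint connected sets $T_1,\ldots,T_d\subseteq G_{c_i}\setminus\{v_i\}$, where $T_r$ is adjacent to $v_i$, to $G_{e_{i,r}}$ and to $G_{e'_{i,r}}$. There is also a $j$-fan from $v_i$ to $Z$ whose internal vertices lie in $G_{c_i}\setminus(T_1\cup\cdots\cup T_d)$.
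\end{itemize}
Indeed, the subdivision of $W$ carries a model of $J$. We may choose it so that $G_{c_i}$ contains, for each $r$, the set $T_r$ formed by the $r$th leaf of the $i$th star and the interiors of the three subdivided edges at that leaf. Add to $G_{c_i}$ the interiors of the $j$ subdivided edges from $v_i$ to $Z$. Since $G-Z$ is connected, its remaining vertices can be added one at a time to adjacent branch sets. This proves (1).

\begin{itemize}
\item[(2)] For each $i\in[N]$ there exist $t_i\in V(J)\setminus\{c_i,e_{i,1},\ldots,e_{i,d}\}$ and $d+j+1$ paths from $v_i$, meeting only in $v_i$ and with all internal vertices in $G_{c_i}$, such that one path ends in each of $G_{e_{i,1}},\ldots,G_{e_{i,d}},G_{t_i}$ and one ends at each vertex of $Z$.
\end{itemize}
To see this, let $G'$ be obtained from $G$ by contracting $G_c$ to a vertex $c$, for every $c\ne c_i$. Let $C$ be the set of contracted vertices and $A=C\cup Z$. By (1), $V(G')=G_{c_i}\cup A$. We show that for every $X\subseteq V(G')\setminus\{v_i\}$ with $|X|\le d+j$, the graph $G'-X$ has a path from $v_i$ to $A$.

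If $X\cap C=\emptyset$, this holds because $G-X$ is connected. So let $p=|X\cap C|\ge1$. The sets $T_1,\ldots,T_d$ and the $j$ paths of the fan in (1), with $v_i$ removed, are $d+j$ disjoint sets that avoid $C$. Hence at least $p$ of them avoid $X$. If one of these is a path of the fan, we are done. Otherwise $p$ of the sets $T_r$ avoid $X$. Together they have at least $2p>p$ neighbors in $C$, and one of these neighbors is not in $X$. This gives the required path.

By Menger's theorem, $G'$ has a $(d+j+1)$-fan from $v_i$ to $A$. By (1), it also has a $(d+j)$-fan from $v_i$ to $A$ whose ends are the exits of $c_i$ and the vertices of $Z$. So by Lemma~\ref{Perfect}, the larger fan may be chosen to include these ends. Let $t_i\in C$ be its remaining end. Viewing the paths in $G$ gives (2).

\medskip

We call the union of the paths in (2) {\it spider $i$}, and the paths its {\it legs}. The leg ending in $G_{t_i}$ is the {\it new} leg, and we denote its end by $u_i$. Disjoint paths of $J$ yield disjoint connected subgraphs of $G$. So legs can be extended and joined along disjoint paths of $J$ that avoid the cores of the spiders in use.

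For $i\in[N]$, let $S_i$ be the 1-site $[x_i,x_i+2d-1]\times[-1,1]$, regarded as containing $c_i$. Its ports will be chosen among the exits of $c_i$. These sites are $m$-spaced, and the surroundings of any subfamily consist of cells of $J$. We may assume that

\begin{itemize}
\item[(3)] there is no set $D\subseteq V(J)$, with $J[D]$ connected, such that $t_i\in D$ for $s$ indices $i$ whose sites $S_i$ and their surroundings are disjoint from $D$.
\end{itemize}
For, suppose $D$ is such a set. Apply Lemma~\ref{comb} to $G[G_D]$ and the $s$ vertices $u_i$.

Suppose $(i)$ of that lemma holds, with vertex $z$. Then $n$ of the new legs extend through $G_D$ to paths that end at $z$ and are otherwise disjoint. Assign these spiders to the vertices of $R$, discarding those left over, and apply Lemma~\ref{routing} to $F_2$ and their sites. This joins their legs at the exits into a $TR$ that avoids $G_D\cup Z$. Together with the paths to $z$ and the legs to $Z$, we obtain $TR^{+(j+1)}$.

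Now suppose $(ii)$ holds, and consider one of the $n$ paths, say from $u_i$ to $u_{i'}$. Extend the new leg of spider $i$ along this path, then backwards along the new leg of spider $i'$ to $v_{i'}$, and then along the leg of spider $i'$ ending in $G_{e_{i',1}}$. Now $v_i$ has $d$ legs ending at exits in $S_i$, one leg ending at an exit in $S_{i'}$, and $j$ legs ending in $Z$. Assign a different pair $(i,i')$ to each vertex $a$ of $H^*$, and apply Lemma~\ref{routing} to $F_3$, with $S_i$ as the site of $a$ and $S_{i'}$ as the site of $a'$. Both sites are served by legs of $v_i$, so we obtain a $TH^*$ with $v_i$ representing $a$. This is a $TH$, and adding the legs from its branch vertices to $Z$ gives $TH^{+j}$. So we may assume (3).

\medskip

Let $h=m+1$. Apply (3) with $D$ the set of cells above row $h$, and then with $D$ the set of cells below row $-h$. It follows that the set $I$ of indices $i$ for which $t_i$ lies in a row in $[-h,h]$ satisfies $|I|>N-2s$. For $i\in I$, let $g(i)$ be the index of the block containing $t_i$, and let $Y_i$ be the interval of integers with ends $i$ and $g(i)$. Then

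\begin{itemize}
\item[(4)] at least $2n+1$ of the intervals $Y_i$ are pairwise disjoint.
\end{itemize}
First, suppose some integer $\ell$ lies in $Y_i$ for $2s$ indices $i$. Then $s$ of these indices are less than $\ell$, or $s$ are greater than $\ell$. In the former case they satisfy $g(i)\ge \ell$, and $D=B_\ell\cup\cdots\cup B_N$ contradicts (3). In the latter case $D=B_0\cup\cdots\cup B_\ell$ contradicts (3). So every integer lies in fewer than $2s$ of the intervals. Repeatedly select an interval with least right end, and discard all intervals containing that end. Since $|I|>2s(2n+1)$, this proves (4).

\medskip

List $2n+1$ intervals as in (4) from left to right, and let $I'$ be the set of indices of the second, fourth, \ldots, $2n$th. For $i\in I'$, let $X_i$ consist of the vertices of $J$ that lie in rows $[-h,h]$ and in a block $B_\ell$ with $\ell\in Y_i$. Then $c_i,t_i\in X_i$. Let $X_0=[x_0,x_0+3]\times[-h,h]$. We regard these sets as $h$-sites. They are $m$-spaced and their surroundings consist of cells of $J$, because each $X_i$ with $i\in I'$ has a block of a discarded interval on either side, and $X_0$ lies in the central columns of $B_0$. We claim that

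\begin{itemize}
\item[(5)] for $i\in I'$, the graph $J[X_i]-c_i$ has $d+1$ disjoint paths from $\{e_{i,1},\ldots,e_{i,d},t_i\}$ to row $h$.
\end{itemize}
Send each exit straight up. If $t_i$ is above an exit $e_{i,r}$, send $t_i$ straight up instead, and let the path from $e_{i,r}$ step to $e'_{i,r}$ before going up. If $t_i$ is any other cell in a positive row, send it straight up. If $t_i$ is a core, step to one of its neighbors and go up. In the remaining case, $t_i$ is a cell in a row at most 0. We can then go down to row $-h$, along that row to the first column of $X_i$, and up that column. This proves (5).

\medskip

Assign a different index $i\in I'$ to each vertex $a$ of $H$. As the ports of $X_i$, take the top ends of $d_H(a)$ of the paths in (5), and extend the corresponding legs of spider $i$ along those paths. If $H$ is nonplanar, assign $X_0$ to $q$, with its four top cells as ports. In that case $j=0$, and $J[X_0]$ has disjoint paths joining the first port to the third and the second to the fourth. They run along the four columns of $X_0$ and use the edges
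$$(x_0,-1)(x_0+1,-1),\quad (x_0+1,-1)(x_0+2,0)$$
and
$$(x_0+1,0)(x_0+2,-1),\quad (x_0+2,-1)(x_0+3,-1),$$
respectively.

Now apply Lemma~\ref{routing} to $F_1$ and the assigned sites. If $q$ exists then, by $(ii)$ of that lemma, the two paths in $X_0$ rejoin the two halves of each crossed edge of $H$. So we obtain a $TH$ whose branch vertices are the chosen vertices $v_i$. Adding their legs to $Z$ gives $TH^{+j}$. \qed

\section{Proofs of Theorems \ref{main} and \ref{general}}

We prove Theorem~\ref{general} by induction on $k$. We include the case $k=3$, in which the host graph is required to be 4-connected. That case is Lemma~\ref{base}.

Let $k\ge4$, and let $H_0,\ldots,H_{k-3}$ be given. For $0\le j\le k-4$, apply Lemma~\ref{step} with $d=k-1-j$, $H=H_j$ and $R=H_{j+1}$, and call the resulting graph $W_j$. Then $W_j\in\HH(k-1-j,j)$. By induction, there is an integer $w$ such that every $k$-connected nonplanar graph $G$ of tree-width at least $w$ contains $TW_j^{+j}$ for some $j\le k-4$. Since $d+j+1=k$, Lemma~\ref{step} shows that $G$ contains $TH_j^{+j}$ or $TH_{j+1}^{+(j+1)}$. This proves Theorem~\ref{general}.

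For Theorem~\ref{main}, take $k=4$, $H_0=K_5$ and $H_1=K_4$. Then $H_0\in\HH(4,0)$ and $H_1\in\HH(3,1)$, and both $H_0^{+0}$ and $H_1^{+1}$ are $K_5$. \qed

\section{Sharpness}

\noindent{\it Proof of Theorem~\ref{exact}.} Suppose $(i)$ and $(ii)$ hold. Let $H_0=H$ and, for $j\ge1$, let $H_j$ be $H-Z_j$ together with one isolated vertex. Then $H_j^{+j}$ contains $TH$: map $Z_j$ to the added vertices, and route the edge inside $Z_j$, if there is one, through the isolated vertex. So Theorem~\ref{general} applies.

Conversely, suppose every $k$-connected nonplanar graph of sufficiently large tree-width contains $TH$. For large $n$, the Cartesian products $C_n\Box C_n$ and $C_n\Box C_n\Box K_2$ are nonplanar and have large tree-width. The first is 4-regular and 4-connected, and the second is 5-regular and 5-connected. So $H$ has maximum degree at most $k$.

Let $Q$ be a 5-connected plane triangulation of large tree-width, for instance one obtained from the icosahedron by dividing each face into $n^2$ triangles. Join the two nonadjacent vertices of two triangles that share an edge. The resulting graph is 5-connected, has too many edges to be planar, and can be drawn with one crossing. So $H$ has crossing number at most 1, and $(i)$ holds.

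The dual of $Q$ is 3-regular and 3-connected, and the line graph of the dual is 4-regular and 4-connected. Both are planar and have large tree-width. Given $j\in[k-3]$, let $P$ be the one of degree $k-j$. Then $P^{+j}$ is $k$-connected and nonplanar, so it contains $TH$. For each added vertex that is a branch vertex, put the corresponding vertex of $H$ in $Z_j$. For each added vertex that subdivides an edge of $H$, put an end of that edge in $Z_j$. Then $|Z_j|\le j$ and $P$ contains a subdivision of $H-Z_j$, which gives $(ii)$. \qed

We next show that tree-width cannot be replaced by path-width in Theorem~\ref{main}.

\begin{prop}\label{pathwidth}
For every $n$ there is a $4$-connected nonplanar graph of path-width at least $n$ that contains no $TK_5$.
\end{prop}

\pf Let $M_0$ be the multigraph with two vertices and four parallel edges. Obtain $M_{i+1}$ from $M_i$ by replacing each vertex with a 4-cycle $abcda$ in which $ab$ and $cd$ are doubled, attaching one of the four old edges to each of $a,b,c,d$. Each $M_i$ is 4-regular. It is also 4-edge-connected, by induction: if an edge cut splits a new 4-cycle, then moving the smaller piece to the other side does not enlarge the cut, and each such piece is itself left by at least four edges.

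Obtain $G$ from $M_n$ by replacing each vertex with a copy of $K_{3,4}$, attaching one old edge to each of its four vertices of degree 3. Then $G$ is simple and nonplanar. Let $X\subseteq V(G)$ with $|X|\le3$. If $X$ is the smaller side of one copy, then $G-X$ is connected because $M_n$ has no cut vertex. Otherwise each copy remains connected in $G-X$, and $X$ meets at most three edges of $M_n$. So $G$ is 4-connected.

Call a subset of $V(G)$ a {\it part} if it arises from a vertex of some $M_i$, or from one of the pairs $\{a,b\}$, $\{c,d\}$ above. Exactly four edges leave each part. Every part is a copy of $K_{3,4}$ or the disjoint union of two parts, and $V(G)$ is the disjoint union of two parts.

Suppose $G$ contains $TK_5$. No part contains exactly two or three branch vertices, since six edges would have to leave it. Descending through the parts, we find a copy of $K_{3,4}$ with at least four branch vertices. If it has exactly four, then $K_{4,4}$ contains $TK_5$. But five vertices of $K_{4,4}$ span at most six edges, so a $TK_5$ would need nine vertices. If it has five, then there is a $TK_5$ in the graph obtained from $K_{3,4}$ by adding two disjoint edges on its larger side. That graph is 4-regular on seven vertices, so five of its vertices span at most seven edges, and a $TK_5$ would need eight vertices. Hence $G$ contains no $TK_5$.

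Finally, we show by induction on $i$ that a part arising from a vertex of $M_{n-i}$ has path-width at least $i$. For $i\ge1$ it consists of four connected parts of path-width at least $i-1$, arranged in a cycle. In any path-decomposition, each of the four has at least $i$ vertices in some bag. Take three of them, and consider the one whose bag lies between the other two bags. The other three parts induce a connected graph, which must also meet that bag. So the bag has at least $i+1$ vertices. \qed

\section{Concluding remarks}

A {\it Haj\'os graph} is a graph that contains no $TK_5$, is not 4-colorable, and has the fewest vertices subject to this. Theorem~\ref{main} reduces the question of their existence to a finite computation. Below, $w$ is the constant of that theorem.

\begin{coro}\label{hajos}
Every Haj\'os graph has tree-width less than $w$. Consequently, one can compute from $w$ an integer $N$ such that, if every graph with no $TK_5$ and at most $N$ vertices is $4$-colorable, then every graph with no $TK_5$ is $4$-colorable.
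\end{coro}

\pf A Haj\'os graph is 4-connected by \cite{YZ06}, and nonplanar by the Four Color Theorem \cite{RSST}. So Theorem~\ref{main} bounds its tree-width. The property of containing no $TK_5$ and not being 4-colorable is expressible in monadic second-order logic. By Courcelle's theorem \cite{Co90}, one can construct from $w$ a finite tree automaton that reads a tree-decomposition of width less than $w$, encoded as a binary tree, and accepts exactly when the graph has this property. If the automaton accepts any tree, then it accepts one whose height is at most its number of states. This gives $N$. \qed

Theorem~\ref{main} also gives a linear-time test for $TK_5$ in 4-connected graphs. Test for planarity, then test whether the tree-width is less than $w$ \cite{Bo96}, and if it is, apply Courcelle's theorem.

We have not determined the least possible $w$. The constant in Lemma~\ref{onecrossing} is applied to a very large graph, so the computation in Corollary~\ref{hajos} is far from practical, and Haj\'os' conjecture remains open. Nor have we described the exceptions of small tree-width. Those in Proposition~\ref{pathwidth} are 4-regular, which suggests the following question.

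\begin{ques}
Does every $4$-connected nonplanar graph with minimum degree at least $5$ contain $TK_5$?
\end{ques}

We could not settle this. An affirmative answer would contain the theorem of He, Wang and Yu, and Theorem~\ref{main} shows that any counterexample has tree-width less than $w$.

\end{document}
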